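\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\CH}{CH}

\title{Intersections of Quadrics Beyond the\\ \'Etale Homotopy Obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be the function field of a curve over a $p$-adic field or over a
totally imaginary number field. We construct a smooth intersection of two
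quadrics
\[ X\subset \PP^8_K \]
which has points over all completions of $K$ at discrete valuations, but no
zero-cycle of degree one. Neither the \'etale homotopy obstruction nor the
higher reciprocity obstructions detect this. Hence the analogue over $K$ of
Colliot-Th\'el\`ene's conjecture is false, already for geometrically rational
varieties. We also obtain Fano examples of arbitrarily large dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

By the theorem of Hasse and Minkowski, a quadric over a number field has a
rational point as soon as it has one over every completion.
Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CSS} proved the same for
smooth intersections of two quadrics in $\PP^n$, $n\ge 8$. For smooth projective
rationally connected varieties in general, Colliot-Th\'el\`ene conjectured that
every failure of this principle is due to the Brauer--Manin obstruction. Harpaz
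and Schlank \cite{HS} later showed that this obstruction, applied to \'etale
covers, is exactly the one carried by the \'etale homotopy type.

A parallel theory exists for function fields of curves over arithmetic fields.
Over the function field of a $p$-adic curve, $p\neq2$, Colliot-Th\'el\`ene,
Parimala and Suresh \cite{CPS1} proved the local-global principle for smooth
quadrics of positive dimension, with respect to all discrete valuations. In
\cite{CPS2} they used unramified cohomology to define higher reciprocity
obstructions, which produce counterexamples among torsors under tori. For such
torsors, and the places given by the closed points of the curve, Harari and
Szamuely \cite{HaSz} proved that a reciprocity obstruction is the only one. Over
some two-dimensional geometric fields the Brauer--Manin obstruction is
insufficient for homogeneous spaces, but the defect is repaired by descent under
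tori \cite{IL,GL}.

One is led to ask whether rationally connected varieties over these function
fields are governed by obstructions of this kind, once the whole \'etale
homotopy type is allowed. We show that they are not.

\begin{maintheorem}
Let $k$ be a finite extension of $\QQ_p$ or a totally imaginary number field,
and let $K$ be the function field of a smooth projective geometrically integral
curve over $k$. Consider the following families.
\begin{enumerate}
\item[(a)] Intersections of two quadrics in $\PP^8_K$.
\item[(b)] Intersections of $s$ quadrics in $\PP^n_K$, for any fixed $s,n$ with
$s+12\le n\le 8s-8$.
\item[(c)] Quartic hypersurfaces in $\PP^n_K$, for any fixed $n$ with
$13\le n\le 56$.
\end{enumerate}
Each family contains a smooth complete intersection $X$ with $X(K)=\emptyset$
that has a collection of local points, one at each discrete valuation of $K$,
surviving the \'etale homotopy obstruction and all reciprocity obstructions. In
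case (a), $X$ has no zero-cycle of degree one.
\end{maintheorem}

All these varieties are Fano, and those in (a) are geometrically rational. Over
number fields the Hasse principle is a theorem for family (a) by \cite{CSS}, and
for family (c) with $n\ge 48$ by \cite{Bi,Sk}. Both theorems therefore fail over
$K$. For instance, over both $\QQ_5(t)$ and $\QQ(\sqrt{-1})(t)$ one may take
\begin{equation}\label{explicit}
\begin{gathered}
y_0^2-2(y_1^2+tz_1^2)-5(y_2^2+tz_2^2)+10(y_3^2+tz_3^2)
 =\Big(1-\frac{25}{t}\Big)x_1^2+(1-t)x_2^2,\\
x_1x_2=125\,(-2y_1z_1-10y_2z_2+30y_3z_3).
\end{gathered}
\end{equation}

The use of the Lefschetz theorem to rule out obstructions is due to Sarnak and
Wang \cite{SW}; see also \cite{Po}. Their examples are defined over number
fields, are of general type, and depend on conjectures of Lang. Our method says
nothing about that problem, or about Colliot-Th\'el\`ene's conjecture itself.

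\subsection{Real Motivation and Outline of the Proof}

\subsubsection{Two Spheres over an Interval}

Let $q$ be a positive definite real quadratic form, let $a,b$ be functions of
$t\in[0,1]$, and consider
\[ q(y)=a(t)x_1^2+b(t)x_2^2,\qquad x_1x_2=0. \]
The real points of a fiber form two disjoint spheres, $q=a(t)$ and $q=b(t)$.
Suppose that the first is empty at $t=0$, that the second is empty at $t=1$, and
that they are never both empty. Then there is no continuous section, and this
remains true after a small perturbation that makes the generic fiber smooth.
This is the classical obstruction by connected components over real curves.
There it is accounted for by cohomological reciprocity laws \cite{CT,Du}.

\subsubsection{The Non-Archimedean Version}

We replace the interval by a segment of Gauss norms on $K$, that is, by a path in
a Berkovich curve \cite{Be}. Definiteness is replaced by anisotropy along this
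segment. The argument goes through with a form $q$ in seven variables, so that
$X$ has dimension six. By the Lefschetz theorem, $X$ has the homotopy groups of
projective space in degrees up to five. But $K$ has cohomological dimension
three, so homotopy fixed points cannot tell $X$ from projective space.

\subsection{Organization of the Paper}

Section \ref{obstructions} defines the obstructions and shows that they vanish
for Fano complete intersections of dimension at least six. Section \ref{segment}
constructs the segment and the two spheres. In Section \ref{examples} we first
check \eqref{explicit} and then prove the Main Theorem.

\section{Homotopy and Reciprocity Obstructions}\label{obstructions}

From now on $k$ and $K$ are as in the Main Theorem. Let $\Omega$ be the set of
all discrete valuations of rank one on $K$. For $v\in\Omega$ we write $K_v$ for
the completion and $K_v^h$ for the henselization. Since $k$ has cohomological
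dimension $2$, the field $K$ and its algebraic extensions $K_v^h$ have
cohomological dimension at most $3$.

\subsection{Unobstructed Local Points}

For a variety $X$ over a field $F$ of characteristic zero, let $X(hF)$ be the set
of components of the space of continuous Galois homotopy fixed points of the
profinite \'etale homotopy type of $X_{\overline F}$ \cite{Qu,HS}. It is
functorial in $X$ and $F$, and receives a natural map from $X(F)$.

For $X$ smooth and proper, let $H^i_\nr(X)$ be the group of global sections of
the Zariski sheaf associated with
$U\mapsto H^i_{\text{\'et}}(U,\QQ/\ZZ(i-1))$. Its elements can be evaluated at
field-valued points of $X$.

\begin{definition}
Let $X$ be a smooth projective variety over $K$. We call
$(x_v)\in\prod_{v\in\Omega}X(K_v)$ \emph{unobstructed} if the following hold.
\begin{enumerate}
\item[(H)] Some element of $X(hK)$ restricts to the class of $x_v$ in $X(hK_v)$
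for every $v$.
\item[(R)] For every $i\ge1$ and $\xi\in H^i_\nr(X)$, some element of
$H^i(K,\QQ/\ZZ(i-1))$ restricts to $\xi(x_v)$ for every $v$.
\end{enumerate}
\end{definition}

Condition (H) says that $(x_v)$ survives the \'etale homotopy obstruction.
Condition (R) implies that the classes $\xi(x_v)$ obey every reciprocity law
obeyed by global classes.

\subsection{Homotopy Fixed Points of Complete Intersections}

\begin{lemma}\label{lefschetz}
Let $F$ be an algebraic extension of $K$, and let $X\subset\PP^n_F$ be a smooth
complete intersection of dimension $d\ge6$. Then $X(hF)\to\PP^n(hF)$ is
bijective.
\end{lemma}

\begin{proof}
Embed $\overline F$ in $\CC$. By the Lefschetz theorem, $X(\CC)\to\PP^n(\CC)$ is
a $d$-connected map of simply connected finite complexes. By the comparison
theorem, the map of geometric profinite homotopy types has a $(d-1)$-connected
fiber $\Phi$, whose homotopy groups are finitely generated
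$\widehat{\ZZ}$-modules.

Fix a homotopy fixed point of $\PP^n$, and consider the spaces of its lifts to
the stages of the relative Postnikov tower. At the stage of $\pi_i\Phi$, the
obstruction to lifting lies in the continuous cohomology group
$H^{i+1}(F,\pi_i\Phi)$. The components and fundamental groups of the space of
choices are given by $H^{i}(F,\pi_i\Phi)$ and $H^{i-1}(F,\pi_i\Phi)$.

Since $\operatorname{cd}F\le3$, the $\varprojlim^1$ sequence shows that
continuous cohomology with these coefficients vanishes in degrees $\ge5$. Only
$i\ge 6$ occurs, so all three groups vanish. Hence the space of lifts to $X$ is
non-empty and connected.
\end{proof}

\subsection{Unramified Cohomology of Fano Complete Intersections}

\begin{lemma}\label{unramified}
Let $X\subset\PP^n_K$ be a smooth Fano complete intersection of dimension at
least $6$. Then $H^i(K,\QQ/\ZZ(i-1))\to H^i_\nr(X)$ is surjective for $i\le3$.
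\end{lemma}

\begin{proof}
By weak Lefschetz and the Hochschild--Serre spectral sequence, every class in
$H^i_{\text{\'et}}(X,\QQ/\ZZ(i-1))$ comes from $\PP^n_K$, and the unramified
cohomology of $\PP^n_K$ comes from $K$. So it is enough to show that \'etale
cohomology surjects onto $H^i_\nr(X)$.

The Bloch--Ogus spectral sequence \cite{BO} gives this for $i\le2$. For $i=3$ it
gives an exact sequence
\[
H^3_{\text{\'et}}(X,\QQ/\ZZ(2))\to H^3_\nr(X)\to
\CH^2(X)\otimes\QQ/\ZZ\to H^4_{\text{\'et}}(X,\QQ/\ZZ(2)).
\]
Embed $K$ in $\CC$. We have $H^3(X(\CC),\QQ)=0$, and $H^4(X(\CC),\ZZ)$ is freely
generated by the square of the hyperplane class. Since $X$ is Fano,
$\CH_0(X_\CC)=\ZZ$. By \cite[Theorem 1]{BS}, on a smooth projective complex
variety with $\CH_0=\ZZ$ and $b_3=0$, homologically trivial cycles of codimension
two are torsion.

It follows that $\CH^2(X)\to H^4(X(\CC),\ZZ)$ is surjective with torsion kernel.
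It therefore becomes an isomorphism after tensoring with $\QQ/\ZZ$, and the last
arrow of the sequence is injective.
\end{proof}

\begin{proposition}\label{unobstructed}
Let $X$ be as in Lemma \ref{unramified}. Every collection of points
$x_v\in X(K_v^h)$, $v\in\Omega$, is unobstructed.
\end{proposition}

\begin{proof}
Any two rational points of projective space lie on an affine line, whose
geometric homotopy type is contractible in characteristic zero. So they define
the same homotopy fixed point. By Lemma \ref{lefschetz}, this element of
$\PP^n(hK)$ lifts to some $\sigma\in X(hK)$. The classes of $\sigma$ and $x_v$
agree in $\PP^n(hK_v^h)$. By the same lemma they agree in $X(hK_v^h)$, and hence
in $X(hK_v)$. This proves (H).

Condition (R) holds for $i\le3$ by Lemma \ref{unramified}. For $i\ge4$ we have
$\xi(x_v)=0$, because $\operatorname{cd}K_v^h\le3$.
\end{proof}

\section{Quadratic Forms Along a Segment}\label{segment}

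We shall repeatedly use that, in a henselian valued field of characteristic zero,
$1+h$ is a square whenever $|h|<|4|$.

\subsection{A Segment of Absolute Values}

Fix a closed point $P$ of the curve, with residue field $E$, and a uniformizer
$t\in K$ at $P$. We choose a $p$-adic field $k'\supseteq E$, a positive integer
$m$, and elements $c_1,c_2,c_3\in K$ that are units at $P$, as follows.
\begin{itemize}
\item If $k$ is $p$-adic, let $k'=E$ and $m=p$. Choose the $c_i$ so that
$\langle1,c_1(P),c_2(P),c_3(P)\rangle$ is the norm form of the quaternion
division algebra over $E$.
\item If $k$ is a number field, choose a prime $\mathfrak p$ of $k$ with a
$k$-embedding $E\subset k'=k_{\mathfrak p}$, and a second prime $\mathfrak p'$.
Let $m$ be the product of their residue characteristics. Let
$\langle1,c_1,c_2,c_3\rangle$ be the norm form of the quaternion algebra over $k$
ramified exactly at $\mathfrak p$ and $\mathfrak p'$.
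\end{itemize}
In both cases $|m|<1$ in $k'$. Put
\[
\psi=\langle1,c_1,c_2,c_3\rangle,\qquad
q=\psi\perp t\langle c_1,c_2,c_3\rangle,\qquad
\varphi=q\perp\langle t\rangle\cong\psi\perp t\psi .
\]
The value $\psi_P$ of $\psi$ at $P$ is anisotropic over $k'$.

Expansion at $P$ embeds $K$ in $k'((t))$. For $R>0$, let $\mathcal A_R$ be the
ring of series $f=\sum_{j\ge0}f_jt^j$ over $k'$ with $|f_j|R^j\to0$, and let
$\mathcal M_R$ be its fraction field. Algebraic power series have a positive
radius of convergence, and $K$ is finitely generated over $k$. So we may fix $R$
such that $K\subset\mathcal M_R$ and
\begin{equation}\label{squares}
c_i=c_i(P)u_i^2,\qquad u_i\in\mathcal A_R,\qquad |u_i-1|_R<1.
\end{equation}
Here $|f|_r=\max_j|f_j|r^j$ is the Gauss norm. For $0<r\le R$ it extends to an
absolute value on $\mathcal M_R$, and for fixed $f$ it is a continuous function
of $r$. We write $\|w\|_r$ for the largest absolute value of a coordinate of a
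vector $w$.

\subsection{Uniform Anisotropy}

\begin{lemma}\label{anisotropy}
There is $\gamma_0>0$ such that, for all $0<r\le R$ and $w,w'\in\mathcal M_R^4$,
\[ |\psi(w)+t\psi(w')|_r\ \ge\ \gamma_0\max\big(\|w\|_r^2,\ r\|w'\|_r^2\big). \]
\end{lemma}

\begin{proof}
By \eqref{squares} we may replace $\psi$ by the constant form $\psi_P$. Clearing
denominators, we may assume $w,w'\in\mathcal A_R^4$. By continuity we may also
assume that no non-zero integer power of $r$ lies in $|k'^\times|$.

By compactness there is $\gamma_0>0$ with $|\psi(e)|\ge\gamma_0\|e\|^2$ for all
$e\in k'^4$. Put $B(e,e')=\psi(e+e')-\psi(e)-\psi(e')$. We claim that
\begin{equation}\label{schwarz}
|B(e,e')|^2\le|\psi(e)|\,|\psi(e')|.
\end{equation}
Otherwise $e,e'\neq0$, and the Newton polygon shows that $\psi(e+Te')$ has two
distinct roots in $k'$. This contradicts anisotropy.

Now let $w=\sum w_jt^j\neq0$, so that
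\[ \psi(w)=\sum_j\psi(w_j)t^{2j}+\sum_{i<j}B(w_i,w_j)t^{i+j}. \]
The non-zero numbers $|\psi(w_j)|r^{2j}$ are distinct and tend to zero. By
\eqref{schwarz}, every term of the second sum is strictly smaller than the
largest of them. Hence
\begin{equation}\label{gauss}
|\psi(w)|_r=\max_j|\psi(w_j)|r^{2j}\ \ge\ \gamma_0\|w\|_r^2 .
\end{equation}
This number lies in $|k'^\times|r^{2\ZZ}$, whereas $|t\psi(w')|_r$ is zero or
lies in $|k'^\times|r^{2\ZZ+1}$. So the absolute value of $\psi(w)+t\psi(w')$ is
the larger of the two.
\end{proof}

\subsection{The Two Spheres}

Let $\eta$ be a power of $m$ with $|\eta|^2<|4|R$, and let $\delta=4m\eta$.
Choose $0<r_0<|4\delta^2|$, and put
\[ I=[r_0,R],\qquad a=1-\frac{\delta^2}{t},\qquad b=1-\frac{t}{\eta^2}. \]
The next proposition says that the sphere $q=a$ is empty at the left end of $I$,
and that the sphere $q=b$ is empty at the right end.

\begin{proposition}\label{ends}
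There is $0<\gamma\le1$ such that, for all $w\in K^8$, $y\in K^7$, $x\in K$ and
$r\in I$,
\[
|\varphi(w)|_r\ge\gamma\|w\|_r^2,\qquad
|q(y)-ax^2|_{r_0}\ge\gamma|x|_{r_0}^2,\qquad
|q(y)-bx^2|_{R}\ge\gamma|x|_{R}^2 .
\]
\end{proposition}

\begin{proof}
The first inequality follows from Lemma \ref{anisotropy}, and it extends to the
completions of $K$. We have
\[
-\frac at=\Big(\frac{\delta}{t}\Big)^2\Big(1-\frac t{\delta^2}\Big),\qquad
-\frac bt=\frac1{\eta^2}\Big(1-\frac{\eta^2}t\Big).
\]
So $-a/t$ is a square in the completion for $|\cdot|_{r_0}$, and $-b/t$ is a
square in the completion for $|\cdot|_R$. Over these fields, rescaling $x$ turns
$q(y)-ax^2$, respectively $q(y)-bx^2$, into $\varphi$. The other two inequalities
follow after decreasing $\gamma$.
\end{proof}

On the other hand, the two spheres are never both empty.

\begin{proposition}\label{local}
For every $v\in\Omega$, at least one of the forms $\psi\perp\langle-a\rangle$ and
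$\psi\perp\langle-b\rangle$ is isotropic over $K_v^h$.
\end{proposition}

\begin{proof}
Since $\psi$ represents $1$, this holds whenever $a$ or $b$ is a square in
$K_v^h$. Note that
\begin{equation}\label{product}
(1-a)(1-b)=(4m)^2 .
\end{equation}
If $v(m)>0$, then one of the two factors has valuation at least $v(4m)>v(4)$, so
$a$ or $b$ is a square. Assume from now on that $v(m)=0$.

Let $k$ be $p$-adic. A subgroup of finite index in $\mathcal O_k^\times$ is
divisible by every prime other than $p$, so $v$ vanishes on
$\mathcal O_k^\times$. As $v(p)=0$, the valuation is trivial on $k$, and its
residue field is $p$-adic. If one of the factors in \eqref{product} has positive
valuation, we are done. Otherwise both are units, and the residue of one of them
has $p$-adic absolute value at most $|4p|$. Then the residue of $a$ or of $b$ is
a non-zero square, and Hensel's lemma applies.

Let $k$ be a number field. If $v$ is non-trivial on $k$, it lies over a prime
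other than $\mathfrak p$ and $\mathfrak p'$. Then $\psi$ is isotropic over the
henselization of $k$ at that prime, which is contained in $K_v^h$. If $v$ is
trivial on $k$, its residue field is a totally imaginary number field. Since
$\delta^2\ne\eta^2$, one of $a,b$ is a unit at $v$. The corresponding form has a
non-degenerate reduction of rank five, which is isotropic by the
Hasse--Minkowski theorem. Hensel's lemma applies again.
\end{proof}

\section{Counterexamples to the Local-Global Principle}\label{examples}

Use coordinates $x=(x_1,x_2)$, $y=(y_0,\dots,y_3)$ and $z=(z_1,z_2,z_3)$ on
$\PP^8$, so that $q=\psi(y)+t\sum c_iz_i^2$. Put
\[
G_1=q(y,z)-ax_1^2-bx_2^2,\qquad G_2=x_1x_2,\qquad
g=\sum_{i=1}^3 i\,c_iy_iz_i .
\]
For $\kappa\in k^\times$, let $X_\kappa\subset\PP^8_K$ be defined by
$G_1=G_2-\kappa g=0$.

The variety $X_\kappa$ is a smooth complete intersection. Indeed, up to a
non-zero factor the determinant of $\lambda G_1+G_2-\kappa g$ is
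\[ \lambda\,(4ab\lambda^2-1)\prod_{i=1}^3(4t\lambda^2-i^2\kappa^2). \]
Since $ab$ has a pole at $P$, this polynomial has nine distinct roots. That is
the usual criterion for smoothness \cite[Proposition 2.1]{Re}. Moreover,
$X_\kappa$ contains the two quadrics
\begin{equation}\label{spheres}
\{z=0,\ x_2=0,\ \psi(y)=ax_1^2\},\qquad \{z=0,\ x_1=0,\ \psi(y)=bx_2^2\}.
\end{equation}

\subsection{An Explicit Example}

Equations \eqref{explicit} have the shape above, with
$(c_1,c_2,c_3)=(-2,-5,10)$, $\kappa=125$, and the simpler constants $\delta=5$,
$\eta=1$. Here all estimates can be made by hand.

\begin{proposition}
The variety \eqref{explicit} has no point over $\QQ_5(t)$, and hence none over
$\QQ(\sqrt{-1})(t)$. Over both fields it has points in every $K_v^h$.
\end{proposition}

\begin{proof}
The quaternion algebra $(2,5)$ over $\QQ(\sqrt{-1})$ is ramified exactly at the
two primes above $5$, and $(1-a)(1-b)=25$. As $5$ is odd, the proof of
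Proposition \ref{local} applies, and gives local points on \eqref{spheres}.

On $\QQ_5^4$ the absolute value of $\psi$ is that of its largest monomial. By
\eqref{gauss} and continuity, the same holds for $\varphi$ and every Gauss norm
on $\QQ_5(t)$. Normalize by $|5|=1/5$, and let $5^{-3}\le r\le5$, so that
$|a|_r,|b|_r\le5$. At a $\QQ_5(t)$-point we have $x\neq0$, because $q$ is
anisotropic, and
\[
|x_1x_2|_r=5^{-3}|g|_r\le5^{-3}r^{-1/2}|q|_r\le5^{-1/2}\|x\|_r^2 .
\]
Thus $|x_1|_r\ne|x_2|_r$ for all such $r$.

At $r=5^{-3}$ the element $-a/t$ is a square in the completion, so
\[ |x_2|_r^2=|bx_2^2|_r=|q-ax_1^2|_r\ge|ax_1^2|_r=5|x_1|_r^2 . \]
In the same way $|x_1|_r^2\ge5|x_2|_r^2$ at $r=5$. This contradicts the
intermediate value theorem.
\end{proof}

\subsection{Absence of Approximate Solutions}

We return to a general field $K$, and allow further variables. For $3\le j\le s$,
let $w^{(j)}$ be a block of at most eight new variables, possibly empty. Let
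$G_j$ be the form in $w^{(j)}$ obtained from $\varphi$ by setting the remaining
variables to zero. Write $w=(x,y,z,w^{(3)},\dots,w^{(s)})$.

\begin{proposition}\label{approximate}
There is $\varepsilon>0$, independent of $s\ge2$ and of the blocks, such that no
non-zero vector $w$ with coordinates in $K$ satisfies
\begin{equation}\label{small}
|G_j(w)|_r\le\varepsilon\|w\|_r^2\qquad\text{for all }1\le j\le s\text{ and all }r\in I.
\end{equation}
\end{proposition}

\begin{proof}
Let $\gamma$ be as in Proposition \ref{ends}, and let $A\ge1$ bound $|a|_r$ and
$|b|_r$ on $I$. Choose $0<\theta<\gamma/A$, and put
$\varepsilon=\theta\gamma/A$, so that $\varepsilon<\gamma$. Suppose that $w\neq0$
satisfies \eqref{small}, and let $r\in I$.

For $j\ge3$ we have $\gamma\|w^{(j)}\|_r^2\le\varepsilon\|w\|_r^2$, so $\|w\|_r$
equals $\|x\|_r$ or $\|(y,z)\|_r$. In the second case
\[
\gamma\|w\|_r^2\le|q(y,z)|_r\le\max\big(\varepsilon\|w\|_r^2,\ A\|x\|_r^2\big).
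\]
In both cases $\gamma\|w\|_r^2\le A\|x\|_r^2$. Hence $x\ne0$, and \eqref{small}
gives
\[ |G_1(w)|_r\le\theta\|x\|_r^2,\qquad |x_1x_2|_r\le\theta\|x\|_r^2 . \]
By the second inequality, $I$ is the union of the closed sets
\[ \{r:|x_2|_r\le\theta|x_1|_r\}\quad\text{and}\quad\{r:|x_1|_r\le\theta|x_2|_r\}. \]
They are disjoint, since $\theta<1$. As $I$ is connected, one of them is all
of $I$.

If it is the first, then at $r=r_0$ we obtain
\[
\gamma|x_1|_r^2\le|q(y,z)-ax_1^2|_r=|G_1(w)+bx_2^2|_r
\le\max(\theta,A\theta^2)\,|x_1|_r^2=\theta|x_1|_r^2 .
\]
This is impossible, because $\theta<\gamma$. If it is the second, the same
computation at $r=R$, with $(a,x_1)$ and $(b,x_2)$ exchanged, gives a
contradiction.
\end{proof}

\subsection{Intersections of Two Quadrics}

The coefficients of $g$ are bounded on $I$. So we may fix a power $\kappa$ of $m$
such that $|\kappa g(w)|_r\le\varepsilon\|w\|_r^2$ for all $w$ and all $r\in I$.

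\begin{theorem}\label{two}
The variety $X_\kappa$ has an unobstructed collection of local points, and has no
zero-cycle of degree one.
\end{theorem}

\begin{proof}
By Proposition \ref{local} and \eqref{spheres}, $X_\kappa$ has a point over every
$K_v^h$. It is a smooth Fano complete intersection of dimension six, so these
points are unobstructed by Proposition \ref{unobstructed}. A $K$-point would
satisfy \eqref{small} with $s=2$, so there is none.

Suppose that $X_\kappa$ has a point over an extension $L/K$ of odd degree. Then
$\lambda G_1+G_2-\kappa g$ is isotropic over $L(\lambda)$, and by Springer's
theorem it is isotropic over $K(\lambda)$. The Amer--Brumer theorem \cite{Br}
says that two quadratic forms have a common zero over $K$ if the generic member
of their pencil is isotropic. So $X_\kappa(K)\neq\emptyset$, a contradiction.
\end{proof}

This proves part (a) of the Main Theorem.

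\begin{remark}
If $k$ is $p$-adic, any two quadratic forms in at least $17$ variables over $K$
have a common zero. This follows from the Amer--Brumer theorem and Leep's theorem
that $K(\lambda)$ has $u$-invariant $16$ \cite{Le}. We have not decided whether
the local-global principle holds for smooth intersections of two quadrics in
$\PP^n_K$ when $9\le n\le15$.
\end{remark}

\subsection{Application to Higher Dimensions}

\begin{lemma}\label{bertini}
Let $Y\subset\PP^n_K$ be smooth of dimension $6$, with $\mathcal I_Y(e)$ globally
generated. Let $n-s\ge12$, and let $F_1,\dots,F_s$ be forms of degree $e$
vanishing on $Y$. Then there are forms $H_1,\dots,H_s$ of degree $e$ vanishing on
$Y$ such that, for all large $M$, the forms $F_j+m^MH_j$ define a smooth complete
intersection.
\end{lemma}

\begin{proof}
Take the $H_j$ general. By Bertini's theorem they meet transversally away from
$Y$. Along $Y$, their differentials are general sections of a globally generated
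bundle of rank $n-6$. These are dependent in codimension $n-s-5>6$, hence
nowhere. So the $H_j$ define a smooth complete intersection. This is an open
condition, so it holds for $H_j+\mu F_j$ for all but finitely many $\mu$. Take
$\mu=m^{-M}$.
\end{proof}

\begin{corollary}
Parts (b) and (c) of the Main Theorem hold.
\end{corollary}

\begin{proof}
In case (c), put $s=8$. In both cases $9\le n+1\le9+8(s-2)$, so we can choose the
blocks $w^{(j)}$ to give $n+1$ variables in all. Put $G_2'=G_2-\kappa g$, and
$G_j'=G_j$ for $j\neq2$. These forms vanish on
$Y=X_\kappa\subset\PP^8\subset\PP^n$, whose ideal is generated in degrees at most
two.

In case (b), apply Lemma \ref{bertini} to $G_1',\dots,G_s'$. In case (c), apply
it to the single quartic $\varphi(G_1',\dots,G_8')$. We get a smooth Fano
complete intersection $X\supset Y$. By Propositions \ref{local} and
\ref{unobstructed}, it has an unobstructed collection of local points.

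Let $w$ represent a $K$-point of $X$, and let $D$ bound the coefficients of the
$H_j$ on $I$. For all $j$ and all $r\in I$ we have
\[
|G_j'(w)|_r\le|m|^MD\,\|w\|_r^2\quad\text{in case (b)},\qquad
\gamma\,|G_j'(w)|_r^2\le|m|^MD\,\|w\|_r^4\quad\text{in case (c)},
\]
the latter by the first inequality of Proposition \ref{ends}. For $M$ large,
independently of $w$, this gives $|G_j'(w)|_r\le\varepsilon\|w\|_r^2$. By the
choice of $\kappa$, the vector $w$ then satisfies \eqref{small}, contrary to
Proposition \ref{approximate}. Hence $X(K)=\emptyset$.
\end{proof}

\end{document}
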